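\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Typical absence of measures of maximal entropy]{Berger domains and Kolmogorov typicality of diffeomorphisms without measures of maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every $C^\infty$ diffeomorphism of a closed manifold has a measure of maximal entropy. Examples of Misiurewicz and Buzzi show that this can fail in finite smoothness. We prove that the failure is not exceptional. For every integer $r\geq2$, every closed manifold of dimension at least two carries an open set of $C^r$ diffeomorphisms whose generic element has no measure of maximal entropy. In dimension at least three the phenomenon is Kolmogorov typical: it occurs at every parameter of the generic element of an open set of $C^r$-families.
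\end{abstract}

\maketitle

\section{Introduction}

The topological entropy of a diffeomorphism is the supremum of the entropies of its invariant probability measures. A measure attaining the supremum is a \emph{measure of maximal entropy}. Building on Yomdin's theory~\cite{Yo}, Newhouse~\cite{N89} proved that such a measure always exists in the $C^\infty$ category. For finite $r$, counterexamples of class $C^r$ were found by Misiurewicz~\cite{Mi} in dimension four and by Buzzi~\cite{Buz} on surfaces. Burguet~\cite{Bur} recovered existence for $C^r$ surface diffeomorphisms whose entropy exceeds $1/r$ times the growth rate of the derivative. The counterexamples are obtained by infinitely many fine adjustments, so one may still hope that \emph{most} $C^r$ diffeomorphisms have a measure of maximal entropy. In the $C^1$ conservative setting this was disproved by Buzzi, Crovisier and Fisher~\cite{BCF}. For $r\geq 2$, Downarowicz and Newhouse~\cite{DN} showed that the entropy function of a locally generic surface diffeomorphism is not upper semicontinuous, which does not prevent it from attaining its supremum. To our knowledge, it has remained open for every $r\geq2$ and in every dimension whether the existence of a measure of maximal entropy is $C^r$-generic.

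A Baire generic set may be invisible from the measurable point of view. Following Kolmogorov, a property is called (locally) \emph{typical} if it holds at Lebesgue almost every parameter for the generic element of an open set of finite-parameter families. Berger showed that infinitely many sinks~\cite{Be16,Be17} and fast growth of the number of periodic points~\cite{Be21} are typical in this sense. Barrientos and Raibekas~\cite{BR} isolated the underlying structure under the name of \emph{Berger domain}: an open set of families in which, densely, the parameter space is covered by regions where a homoclinic tangency persists. By rescaling the dynamics near the tangency for all parameters of a region at once, they obtained the typicality of infinitely many attracting invariant circles. Here we apply their scheme to entropy. We show that the existence of a measure of maximal entropy is not $C^r$-generic in any dimension $m\geq2$, and that its failure is Kolmogorov typical when $m\geq3$.

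Throughout, $M$ is a closed smooth manifold of dimension $m\geq2$ and $r\geq2$ is an integer.

\subsection{Dominant saddles}
The entropy will be governed by a single fixed point.

\begin{defi}\label{def:dominant}
Let $U\subset\Diff^r(M)$ be open and let $P=P_g$ be a fixed point depending continuously on $g\in U$, with multipliers
\[
0<\lambda_{m-1}<\dots<\lambda_1<1<\gamma,\qquad \lambda_1\gamma^2<1 .
\]
Put $\chi(g)=\log\gamma$. We call $P$ \emph{dominant} on $U$ if, for every $g\in U$,
\begin{enumerate}[label=(\roman*)]
\item $h_\mu(g)<\chi(g)/r$ for every invariant probability measure $\mu$;
\item every ergodic $\mu$ with $h_\mu(g)\geq\chi(g)/(2r)$ is hyperbolic.
\end{enumerate}
\end{defi}

\begin{mainthm}\label{thmA}
There are a non-empty open set $U\subset\Diff^r(M)$ with a dominant saddle and a residual subset of $U$ on which $\htop(g)=\chi(g)/r$. In particular, a generic $g\in U$ has no measure of maximal entropy.
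\end{mainthm}

By Newhouse's theorem, $\htop(g)<\chi(g)/r$ for every $C^\infty$ element of $U$. Thus ``residual'' cannot be improved to ``open and dense''. It also follows that \emph{the topological entropy is discontinuous in the $C^r$-topology at every $C^\infty$ element of $U$}, hence on a dense subset of $U$.

It is known that horseshoes with entropy close to $\chi/r$ can be created from a flat homoclinic tangency~\cite{N78,DN,Buz}. The main new point is the upper bound~(i). It has to be strict, with exactly the same constant, for \emph{all} diffeomorphisms in an open set, so no error term can be allowed in the Yomdin-type estimates. As in Buzzi's example, we concentrate the expansion at one dissipative saddle. We then prove a summable reparametrization estimate for the passage of an arbitrary $C^r$ curve near this saddle.

\subsection{Berger domains}
Let $f=(f_a)_{a\in\I^k}$, $\I=[-1,1]$, be a $C^\infty$ family with values in an open set with a dominant saddle $P_a$. We say that $f$ is \emph{linear near $P$} if there is a smooth family of charts centered at $P_a$ in which $f_a$ is linear and diagonal near the origin.

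The \emph{multiplicity} of a homoclinic point is the order of vanishing, along the curve $W^u(P_a)$, of a local equation of the hypersurface $W^s(P_a)$. A homoclinic tangency is \emph{leading} if the forward iterates of its tangent line converge to the eigenline of $\lambda_1$. It is \emph{simple} (compare~\cite{GST08}) if it is leading, has multiplicity two, and the backward iterates of the tangent hyperplane of $W^s(P_a)$ converge to the sum of the other eigenlines.

A \emph{persistent tangency} over a closed box $J\subset\I^k$ is a homoclinic tangency of $P_a$ of constant multiplicity, depending smoothly on $a$ in a neighborhood of $J$ in $\I^k$. We shrink such neighborhoods freely. Persistent tangencies are \emph{independent} if any two of them have different orbits wherever both are defined. We use the following variant of the notion introduced in~\cite{BR}.

\begin{defi}\label{def:Berger}
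An open set $\mathscr U$ of $C^r$-families, with values in an open set with a dominant saddle $P$, is a \emph{dominant Berger domain} if it has a dense subset $\mathscr D$ of $C^\infty$ families, linear near $P$, with the following property. For each $f\in\mathscr D$, the cube $\I^k$ is covered by finitely many closed boxes, each carrying $r$ simple persistent tangencies, and all these tangencies are independent.
\end{defi}

\begin{mainthm}\label{thmB}
If $m\geq3$, then for every $k\geq1$ there is a non-empty dominant Berger domain of $k$-parameter $C^r$-families of diffeomorphisms of $M$.
\end{mainthm}

\subsection{Typical absence of measures of maximal entropy}

\begin{mainthm}\label{thmC}
Every dominant Berger domain has a residual subset $\mathscr R$ such that, for every $f\in\mathscr R$ and every $a\in\I^k$,
\[
\htop(f_a)=\chi(f_a)/r\quad\text{and}\quad f_a\text{ has no measure of maximal entropy.}
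\]
\end{mainthm}

Theorems~\ref{thmB} and~\ref{thmC} give the announced typicality, for any number of parameters. Since subshifts have measures of maximal entropy, none of these $f_a$ has a principal symbolic extension; the locally generic version of this fact is due to~\cite{DN}. As in~\cite{Be16,BR}, typicality refers to an open set of families, and we do not obtain it on surfaces.

The proof needs tangencies of high multiplicity that persist over a covering of the whole parameter space. For a single surface diffeomorphism, tangencies of high multiplicity were produced by Gonchenko, Turaev and Shilnikov~\cite{GTS07}. Mints and Turaev~\cite{MT} recently extended this to all dimensions, and obtained flat tangencies persisting over some ball of parameters for a dense set of families meeting a Newhouse domain. We carry out the argument of~\cite{GTS07} over a prescribed box of parameters, in the spirit of the parametrized rescaling of~\cite{BR}.

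\subsection{Topology of families and notation}
A $C^r$-family is a $C^r$ map $(a,z)\mapsto f_a(z)$ from $\I^k\times M$ to $M$ such that every $f_a$ is a diffeomorphism. With the uniform $C^r$-topology these families form a Baire space, in which $C^\infty$ families are dense. In coordinates, $|\cdot|$ is the maximum norm and $\|\cdot\|_r$ is the largest of the uniform norms of the derivatives of orders $0,\dots,r$. Points of $\R^m$ are written
\[
z=(\xi,y)=(x,w,y),\qquad \xi=(x,w)\in\R\times\R^{m-2},\quad y\in\R .
\]
Auxiliary notation is local to each section.

\subsection{Structure of the paper}
Dominant saddles are constructed in \S\ref{sec:dominant}. Theorem~\ref{thmB} is proved in \S\ref{sec:Berger}, and Theorems~\ref{thmA} and~\ref{thmC} in \S\ref{sec:final}. The proof of Theorem~\ref{thmC} does not use \S\ref{sec:Berger}.

\section{Dominant saddles: a robust entropy bound}\label{sec:dominant}

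Fix $2<\omega_1<\dots<\omega_{m-1}<3$ such that $1,\omega_1,\dots,\omega_{m-1}$ are rationally independent. Fix also a smooth $\psi:\R^m\to[0,1]$, equal to $1$ on $\{|z|\leq1\}$ and supported in $\{|z|<2\}$. For $\delta>0$ and $L>1$, let $\varphi^t$ and $\varphi_L^t$ be the flows of
\[
X=(-\omega_1\xi_1,\dots,-\omega_{m-1}\xi_{m-1},y)\quad\text{and}\quad X_L=\big(1+(L-1)\psi(z/\delta)\big)X .
\]
As $2e^3<41$, the diffeomorphism $G=\varphi^{-1}\circ\varphi^1_L$ is supported in $V=\{|z|\leq41\delta\}$. It preserves $\{y=0\}$ and $\{\xi=0\}$.

\begin{prop}\label{prop:dominant}
Let $F$ be a $C^\infty$ diffeomorphism of $M$ which, in a chart centered at $P$, coincides with $\varphi^1$ on $\{|z|\leq1\}$. If $\delta$ is small and then $L$ is large, $P$ is dominant on a $C^r$-neighborhood of $F\circ G$.
\end{prop}

Nothing is assumed about $F$ away from $P$. We will use Ruelle's inequality~\cite{Ru}, which bounds the entropy of an ergodic measure by the sum of its positive Lyapunov exponents, and the following form of Katok's theorem.

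\begin{thm}[{\cite{Ka}; see~\cite{ACW} for this formulation}]\label{thm:Katok}
Let $\mu$ be an ergodic hyperbolic measure with positive entropy of a $C^2$ diffeomorphism $g$. Let $\mathcal V$ be a weak$^*$ neighborhood of $\mu$ and $\eps>0$. Then $g$ has a horseshoe $K$, with the same unstable dimension as $\mu$, such that $\htop(g|_K)>h_\mu(g)-\eps$ and every invariant probability measure on $K$ belongs to $\mathcal V$.
\end{thm}

\subsection{Passage of a curve near the saddle}
The first lemma is a weak form of a result of Ghisi and Gobbino~\cite{GG}. We include a short proof.

\begin{lem}\label{lem:variation}
If $y\in C^r([0,1])$ satisfies $|y'|\leq1$ and $|y^{(r)}|\leq1$, then the total variation of $|y|^{1/r}$ is at most $4r$.
\end{lem}

\begin{proof}
The variation is lower semicontinuous, so we may assume that $y$ is a non-constant polynomial. Cut $[0,1]$ at every $(r-1)$-th zero of $y'$ in $(0,1)$. Each resulting closed interval $J$ consists of at most $r-1$ intervals of monotonicity of $y$. Hence the variation of $|y|^{1/r}$ on $J$ is at most $2(r-1)(\operatorname{osc}_Jy)^{1/r}$. Every $J$ but the last contains $r-1$ zeros of $y'$. By Rolle's theorem each of $y',\dots,y^{(r-1)}$ vanishes in $J$, so $\operatorname{osc}_Jy\leq|J|^r$. On the last interval $\operatorname{osc}_Jy\leq1$. Summing gives the claim.
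\end{proof}

\begin{lem}\label{lem:passage}
There are $c,\eta,C>0$, depending only on $m$ and $r$, with the following property. On $B=\{|z|\leq1\}$ let
\[
g(\xi,y)=\big(\Lambda\xi+u(\xi,y),\ \gamma y+v(\xi,y)\big),\qquad \|\Lambda\|\leq\tfrac14,\quad\gamma\geq2,\quad\|(u,v)\|_r\leq\eta,
\]
where $(u,v)$ and its derivative vanish at $0$ and $v(\xi,0)=0$. Let $\sigma=(\xi,y):[0,1]\to\{|z|\leq c\}$ be a $C^r$ curve with $|\sigma^{(j)}|\leq1$ for $1\leq j\leq r$. Then there are countably many affine maps $\theta_i:[0,1]\to[0,1]$ and integers $n_i\geq0$ such that
\begin{enumerate}[label=(\arabic*)]
\item the images of the $\theta_i$ cover $\{t:y(t)\neq0\}$;
\item $\|g^l\circ\sigma\circ\theta_i\|_r\leq1$ for $0\leq l\leq n_i$, and $|y|\geq c/(8\gamma)$ along $g^{n_i}\circ\sigma\circ\theta_i$;
\item $\sum_i\gamma^{-(n_i+1)/r}\leq C$.
\end{enumerate}
\end{lem}

\begin{proof}
For $s\in\{c2^{-j}:j\geq0\}$, consider the components $J$ of $\{t:s/4<|y(t)|<2s\}$ that meet $\{s/2<|y|\leq s\}$. Together they cover $\{y\neq0\}$, with multiplicity at most three. Unless $J=[0,1]$, the variation of $|y|^{1/r}$ on $J$ is at least a fixed multiple of $s^{1/r}$. By Lemma~\ref{lem:variation}, the sum of $s^{1/r}$ over all pairs $(s,J)$ is bounded in terms of $r$. Cut $\overline J$ into $\lceil|J|s^{-1/r}\rceil$ equal pieces and parametrize each piece by an affine map $\theta$. Then
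\begin{equation}\label{eq:sum}
\sum_{\text{pieces}}s^{1/r}\leq\sum_{(s,J)}\big(|J|+s^{1/r}\big)\leq C(r).
\end{equation}
For a given piece put $s_l=\gamma^ls$ and let $n$ be the largest integer with $s_n\leq c$. As $\gamma^{-(n+1)}<s/c$, assertion (3) follows from~\eqref{eq:sum}.

Write $(\xi_l,y_l)=g^l\circ\sigma\circ\theta$. We have $|y_0|\leq2s$ and $|y_0^{(r)}|\leq s$, so $\|y_0\|_r\leq C_1s$ by interpolation, with $C_1=C_1(r)$. Choose $c\leq2^{-r}$ with $(C_1+1)c\leq1$. We prove by induction on $l\leq n$ that
\begin{equation}\label{eq:induction}
\|\xi_l\|_r\leq2^{-l-1}+s_l,\qquad|\xi_l'|\leq2^{-l}s^{1/r}+s_l,\qquad\|y_l/s_l-y_0/s\|_r\leq\tfrac18 .
\end{equation}
These inequalities imply (2), and they hold for $l=0$. Assume them up to $l<n$ and put $e_l=2^{-l}+s_l$. The function $u(\xi_l,y_l)$ has $C^r$ norm $O(\eta e_l)$ and first derivative $O(\eta)(|\xi_l'|+s_l)$. For small $\eta$ this gives the first two inequalities at step $l+1$.

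For the third one we claim that
\begin{equation}\label{eq:v}
\|v(\xi_l,y_l)\|_r=O(\eta s_le_l).
\end{equation}
At order zero this follows from $v=O(\eta|z||y|)$. A derivative of order $1,\dots,r$ is a sum of terms in which $\partial_\xi^p\partial_y^qv$ is applied to $p$ derivatives of $\xi_l$ and $q$ derivatives of $y_l$. If $q\geq1$ and $p+q\geq2$, the bound is immediate. If $(p,q)=(0,1)$, use $\partial_yv=O(\eta|z|)$. If $q=0$ and $1\leq p<r$, use $\partial_\xi^pv=O(\eta|y|)$. The only remaining term is
\[
\partial^r_\xi v\,(\xi_l')^{r}=O\big(\eta(2^{-l}s+s_l^2)\big)=O(\eta s_le_l),
\]
where we used $r\geq2$. This proves~\eqref{eq:v}. Hence $\|y_{l+1}/s_{l+1}-y_l/s_l\|_r=O(\eta e_l)$. Since $\sum_{l\leq n}e_l\leq4$, the induction closes when $\eta$ is small.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:dominant}}
Put $\Phi=F\circ G$. Below, $g$ ranges over a $C^r$-neighborhood of $\Phi$, chosen after all the constants, and $\chi=\chi(g)$, which is close to $L$. The multipliers of $\Phi$ at $P$ are $e^{-\omega_iL}$ and $e^L$, as Definition~\ref{def:dominant} requires. Partition $M$ into
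\[
V_1=\{|z|<e^{-3L}\},\qquad T=\{e^{-3L}\leq|z|\leq42\delta\},\qquad O=M\setminus(V_1\cup T).
\]
Call a quantity \emph{moderate} if it is at most $Ce^{AL}$, where $A$ depends only on $m,r$, and $C$ is independent of $L$ and $g$. In the coordinate $z/\delta$, the derivatives of $X_L$ of orders $1,\dots,r$ are $O(L)$, uniformly in $\delta$. By Gronwall's inequality the $C^r$ norm of $g$ is moderate. Outside $V$ it is bounded in terms of $F$ alone.

\medskip\noindent\emph{Step 1: reparametrization.}
Embed $M$ in a Euclidean space. Call a $C^r$ curve $\sigma:[0,1]\to M$ \emph{small} if its derivatives of orders $1,\dots,r$ are at most $e^{-4L}$. We claim that there are $A=A(m,r)$ and $C_0=C_0(F)$ such that, for large $L$, every small curve has a countable set of \emph{successors} $(\theta,t)$ with the following properties. The map $\theta:[0,1]\to[0,1]$ is affine, $t\geq1$, and $g^t\circ\sigma\circ\theta$ is small. The intermediate iterates of $\sigma\circ\theta$ have uniformly bounded first derivative. The images of the maps $\theta$ cover $\sigma^{-1}(M\setminus W^s(P))$. Moreover, one of the following holds:
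\begin{enumerate}[label=(\alph*)]
\item there are at most $C_0$ successors, all with $t=1$;
\item $\sum e^{-\chi t/r}\leq e^{AL}$, where the sum is over the successors, and for each $z$ on $\sigma\circ\theta$ the points $z,\dots,g^{t-1}(z)$ avoid $O$ and at least one of them lies in $T$.
\end{enumerate}

Indeed, the derivatives of $g\circ\sigma$ are at most a constant times $e^{-4L}$ times the $C^r$ norm of $g$ along $\sigma$. So subdivision into equal intervals gives (a) if $\sigma$ misses $V$. If $\sigma$ meets $V$ and misses $V_1$, then it lies in $T$, and subdivision into a moderate number of intervals gives (b) with $t=1$.

Suppose that $\sigma$ meets $V_1$. The map $\Phi$ is linear on $\{|z|\leq2R\}$, where $R=\delta e^{-L}/2$. Local stable manifolds depend continuously on $g$ in the $C^r$-topology. Hence there are coordinates, $C^r$-close to $z/R$, in which $g$ has the form of Lemma~\ref{lem:passage}. For large $L$ the curve $\sigma$ satisfies the hypotheses of that lemma in these coordinates. The unit box $B$ lies in $V$. The curves $g^{n_i}\circ\sigma\circ\theta_i$ lie in $T$, because $cR/(16\gamma)>e^{-3L}$. Apply $g$ once more and cut each of them into a moderate number of small curves. This gives (b) with $t=n_i+1$. In all cases the multiplicative constants are absorbed by increasing $A$ by one and taking $L$ large.

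Note that $z,\dots,g^{t-1}(z)\in B$ whenever $t>1$, and that $P$ is the only full orbit in $B\supset V_1$. Fix a Riemannian metric that is Euclidean on $\{|z|\leq1\}$. We may also assume that $\|Dg\|\leq C_0$ on $O$ and $\|Dg\|\leq e^{AL}$ everywhere.

\medskip\noindent\emph{Step 2: visits to $T$ are rare.}
Fix an integer $N\geq224\,mrA$, and then $\delta$ with $42\delta e^{3(N+7)}<1$. Let $z\in T$. Follow the flow $\varphi_L^t$ forward if $|y|\geq|\xi|$, and backward if $|\xi|\geq|y|$. Then $\log|z|$ increases at rate at least $1$. The rate is at least $L$ while $|z|\leq\delta$, and at most $3$ while $|z|\geq2\delta$. As $e^4>42$, the corresponding iterates $\Phi^{\pm j}(z)$ lie in $O$ for $7\leq j<7+N$. Since $T$ is compact and $O$ is open, the same is true for $g$.

Thus every visit of an orbit to $T$ occurs at most $7$ steps before or after a maximal run of at least $N$ consecutive visits to $O$. Each such run accounts for at most $14$ visits to $T$. Therefore every invariant probability measure satisfies
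\begin{equation}\label{eq:rare}
\mu(T)\leq\frac{14}N\,\mu(O).
\end{equation}

\medskip\noindent\emph{Step 3: hyperbolicity.}
Let $\mu$ be ergodic, with exponents $\chi_1\geq\chi_2\geq\cdots$. On $V_1$ we have $\|\wedge^2Dg\|\leq1$. If $\chi_2\geq0$, then Ruelle's inequality and~\eqref{eq:rare} give
\[
h_\mu(g)\leq m(\chi_1+\chi_2)\leq m\int\log\|\wedge^2Dg\|\,d\mu\leq2m\log C_0+\frac L{8r}<\frac\chi{2r}
\]
for large $L$. So if $h_\mu(g)\geq\chi/(2r)$, then $\chi_1>0>\chi_2$. This proves (ii).

\medskip\noindent\emph{Step 4: the strict bound.}
By ergodic decomposition it suffices to prove (i) for ergodic $\mu$ with $h_\mu(g)\geq\chi/(2r)$. We have $\mu(O)>0$, since otherwise~\eqref{eq:rare} would force $\mu$ to be the Dirac mass at $P$. The function
\[
\phi=AL\,\mathbf 1_T-(\chi/r-\log C_0)\,\mathbf 1_O
\]
is upper semicontinuous for large $L$, and by~\eqref{eq:rare}
\begin{equation}\label{eq:negative}
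\int\phi\,d\mu\leq-\frac\chi{2r}\,\mu(O)<0 .
\end{equation}
Fix $\beta$ with $\int\phi\,d\mu<\beta<0$. Let $K$ be a horseshoe given by Theorem~\ref{thm:Katok} for the open set $\mathcal V=\{\nu:\int\phi\,d\nu<\beta\}$. Its unstable dimension is one, and $P\notin K$ because $\phi(P)=0$. By upper semicontinuity, $\sum_{i<n}\phi(g^iz)\leq n\beta$ for all $z\in K$ and all large $n$.

Give a successor the weight $1/C_0$ in case (a), and $e^{-\chi t/r-AL}$ in case (b). The weights of the successors of a curve add up to at most $1$. In both cases,
\begin{equation}\label{eq:weight}
-\log(\text{weight})\leq\sum_{i<t}\big(\chi/r+\phi(g^iz)\big)\quad\text{for every $z$ on }\sigma\circ\theta .
\end{equation}
Start from a small curve $\sigma$ and take successors repeatedly, stopping as soon as the total time is at least $n$. Multiply the weights along each chain. The total weight of the stopped chains is at most $1$, and the corresponding pieces of $\sigma$ cover its intersection with $K$. Orbits in $K$ stay in $B$ for a bounded number of consecutive steps. So a chain whose piece meets $K$ has total time $n+O(1)$. By~\eqref{eq:weight}, there are $O(e^{n(\chi/r+\beta)})$ such chains.

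The first $n$ iterates of each piece have uniformly bounded derivative. Hence, for every $\rho>0$, the points of $K$ on $\sigma$ are covered by $O(\rho^{-1}e^{n(\chi/r+\beta)})$ Bowen balls of length $n$ and radius $\rho$. By the local product structure, there are finitely many small unstable curves such that each point of $K$ lies in the stable manifold of size $\rho$ of a point of $K$ on one of these curves. It follows that $\htop(g|_K)\leq\chi/r+\beta$. Letting $\eps\to0$ in Theorem~\ref{thm:Katok}, we get $h_\mu(g)\leq\chi/r+\beta<\chi/r$. \qed

\section{Berger domains: Proof of Theorem~\ref{thmB}}\label{sec:Berger}

We use a version of Berger's parablender~\cite{Be16}, studied through its action on jets as in~\cite{BCP}. As in~\cite{Be17}, an auxiliary fixed point $S$ with two expanding directions converts heteroclinic intersections into tangencies. We add branches that expand the central direction. They serve to control the parameter derivatives of top order $r$.

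\subsection{The model}
Let $\mathcal B$ be the set of pairs $b=(s,\lambda)$, where $\lambda\in\{2/3,3/2\}$ and $s=(s_\alpha)$ is a choice of signs $\pm1$ indexed by the multi-indices $\alpha\in\mathbb N^k$ of order $|\alpha|\leq r$. Put $\pi_s(a)=\sum s_\alpha a^\alpha$ and $D=4^kr$. Choose distinct points $w_*$ and $w_b$, $b\in\mathcal B$, in $\{|w|<1/2\}$. Choose distinct numbers $y_1,\dots,y_D$ and $y_b$, $b\in\mathcal B$, in $(-1/2,1/2)$.

In a chart $\R^m$ of $M$ take three points $P,S,Q$ far from each other. Near each of them use the translated coordinates $(x,w,y)$. For $a$ near $0$ we prescribe $F_a$ as follows.
\begin{enumerate}[label=(M\arabic*)]
\item On the unit box $B_P$ at $P$, $F_a=\varphi^1$.
\item On the unit box $B_S$ at $S$, $F_a(x,w,y)=(\gamma_1x,\Omega w,\gamma_2y)$. Here $1<\gamma_1<3<\gamma_2$, the matrix $\Omega$ is diagonal with entries in $(0,1/4)$, and the logarithms of the $m$ multipliers are rationally independent.
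\item\label{M3} On the box $Q_b=\{|x|\leq10,\ |w|\leq2,\ |y-y_b|\leq2\kappa\}$ at $Q$,
\[
F_a(x,w,y)=\big(\lambda x+\pi_s(a),\ \kappa w+w_b,\ (y-y_b)/\kappa\big).
\]
\item A small box centered at $(0,0,2)$ near $P$ is sent onto a thin box around the segment $\{x=0,\ w=w_*,\ |y|\leq2\}$ at $Q$, by an affine map with positive diagonal linear part.
\item For $1\leq l\leq D$, a thin box $E_l$ around $\{x=0,\ |w|\leq2,\ y=y_l\}$ at $Q$ is sent by a homothety of positive ratio onto a small box in $B_S\setminus F_a(B_S)$ centered on $\{x=y=0\}$.
\item\label{M6} A small box centered at the point $q=(0,0,2)$ near $S$ is sent to a neighborhood of $p=(1/2,0,0)\in B_P$ by $(x,w,2+v)\mapsto(1/2+v,\ w,\ v^2-x)$.
\end{enumerate}
Take $\kappa\leq1/100$ and the auxiliary boxes so that the domains are pairwise disjoint, and so are the images. All these maps preserve orientation. By the disc theorem, $F_0$ extends to a compactly supported diffeomorphism of $\R^m$, hence to $M$. Cutting off the translations by $\pi_s(a)-\pi_s(0)$ extends $F_a$ to a smooth family.

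Apply Proposition~\ref{prop:dominant} to $F_0$. We obtain $G$ and a neighborhood $U$ of $F_0\circ G$. Put $\Phi_a=F_a\circ G$. Let $\eta>0$ be small. In this section the constants in $O(\eta)$ depend only on the model. We use a small cube $I$ centered at $0$ as parameter space; a linear change of parameter identifies it with $\I^k$. If $I$ and a $C^r$-neighborhood $\mathscr U$ of $(\Phi_a)_{a\in I}$ are small enough, every $f\in\mathscr U$ has the following properties.
\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} Each $f_a$ lies in $U$. Its multipliers at $P_a$ and at $S_a$ are positive and simple, with no resonance of order at most $r$.
\item On each $Q_b$, $f$ is $\eta$-close to \ref{M3} in the $C^r$ norm. The Taylor coefficients of $\pi_s$ at any point of $I$ are $\eta$-close to the $s_\alpha$.
\item $W^u(P_a)$ contains a curve $C^0_a$ and $W^s(S_a)$ contains discs $Z^l_a$ which, as families, are $\eta$-close in the $C^r$ norm to
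\[
\{x=0,\ w=w_*,\ |y|\leq3/2\}\quad\text{and}\quad\{x=0,\ |w|\leq1,\ y=y_l\}.
\]
The negative iterates of $C^0_a$ and the positive iterates of $Z^l_a$ avoid $E_1,\dots,E_D$.
\item\label{U4} There is a fixed open neighborhood $\mathcal N$ of $(p,\R\partial_x)$ in the space of tangent lines such that a homoclinic tangency of multiplicity two is simple under the following two conditions. First, its orbit has a point on $W^s_{loc}(P_a)$ whose tangent line belongs to $\mathcal N$. Second, it has a point on $C^0_a$ at which $TW^s(P_a)$ contains an $(m-2)$-plane of slope at most $1$ over the $w$-space.
\item\label{U5} At some point near $q$, the hypersurface $f_a^{-1}(W^s_{loc}(P_a))$ is transverse to $W^u(S_a)$ and quadratically tangent to a leaf of the strong unstable foliation of $W^u(S_a)$. The image of the tangent line belongs to $\mathcal N$.
\end{enumerate}

Only the last two properties need comment. The eigenline of $\lambda_1$ at $P$ is a hyperbolic attracting fixed point for the action on lines tangent to $W^s(P)$. The sum of the other eigenlines is a hyperbolic attracting fixed point for the backward action on hyperplanes containing $TW^u(P)$. For $\Phi_0$ the lines and hyperplanes in \ref{U4} lie in the respective basins: the $x$-axis is invariant, and along the $y$-axis the derivative of $\varphi^t_L$ is diagonal modulo $\partial_y$, with $x$ the least contracted coordinate. Compact subsets of these basins persist under perturbation, which gives \ref{U4}.

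For \ref{U5}, the hypersurface has an equation $C^2$-close to $v^2-x=0$, and the strong unstable leaves are $C^2$-close to the vertical lines in $\{w=0\}$, see~\cite{HPS}. The minimum of this equation along a leaf is non-degenerate, depends continuously on the leaf, and changes sign.

We will prove that $\mathscr U$ is a dominant Berger domain.

\subsection{Slowly unfolding heteroclinic intersections}

\begin{prop}\label{prop:slow}
Let $f\in\mathscr U$ be $C^\infty$ and let $\eps>0$. For every sufficiently small $\varrho>0$, every $a_0\in I$ and every $l$, there are a smooth function $\Delta$ and a smooth family of points $z_a$, defined for $a\in I$ with $|a-a_0|\leq2\varrho$, such that
\begin{enumerate}[label=(\arabic*)]
\item $z_a$ is the image of a point of $C^0_a$ under a fixed non-empty composition of branches $f_a|_{Q_b}$;
\item $z_a+\Delta(a)\partial_x\in Z^l_a$;
\item $|\partial^\alpha\Delta|\leq\eps\varrho^{r-|\alpha|}$ for $|\alpha|\leq r$.
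\end{enumerate}
\end{prop}

The proof consists in pulling back $Z^l$. Fix $a_0$. A \emph{disc} $Z$ is the germ at $a_0$ of a smooth family of graphs $(x,y)=\zeta(a,w)$ over $\{|w|\leq1\}$. Write
\[
\zeta_\alpha(w)=(\zeta^x_\alpha,\zeta^y_\alpha)(w)=\partial_a^\alpha\zeta(a_0,w)/\alpha!\,.
\]
The disc is \emph{admissible} if
\[
|\zeta^x_\alpha|\leq2,\ \ |\zeta^y_\alpha|\leq1\quad(|\alpha|<r),\qquad\|D^j_w\zeta_\alpha\|\leq\tfrac1{10}\quad(j\geq1,\ j+|\alpha|\leq r).
\]
No bound is imposed on $\zeta_\alpha$ for $|\alpha|=r$. Let $|Z|_0$ be the supremum of these coefficients. Let $|Z|_1$ be the supremum of $\|D_w^j\zeta_\alpha\|$ over $j\geq1$ and $j+|\alpha|=r+1$. The discs $Z^l$ are admissible at every $a_0$.

\begin{lem}\label{lem:pullback}
Let $Z$ be admissible. Let $b=(s,\lambda)$, where $\lambda$ is arbitrary and $s_\alpha\zeta^x_\alpha(0)\geq0$ for all $\alpha$. Then the preimage of $Z$ in $Q_b\cap\{|w|\leq1\}$ is an admissible disc $Z'$. For $|\alpha|=r$,
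\begin{equation}\label{eq:top}
\zeta'_\alpha(w)=A(w)\big(\zeta_\alpha(\bar w)-(s_\alpha,0)+O(\eta)\big),\qquad A(w)=\operatorname{diag}(1/\lambda,\kappa)+O(\eta).
\end{equation}
Here $\bar w$ is the $w$-coordinate of the image point, and $A(w)$ is the map $TM/TZ\to TM/TZ'$ induced by $Df_{a_0}^{-1}$, both quotients being identified with the $(x,y)$-plane. Moreover,
\begin{equation}\label{eq:lip}
|Z'|_1\leq\tfrac12|Z|_1+O(\eta)|Z|_0+K,
\end{equation}
where $K$ depends only on $f$.
\end{lem}

\begin{proof}
Write $h=(x,y)$, and let $f^h,f^w$ be the components of $f$. The function $\zeta'$ is the solution, given by the contraction principle, of
\begin{equation}\label{eq:implicit}
f^h(a,w,\zeta')=\zeta\big(a,f^w(a,w,\zeta')\big).
\end{equation}
For the map in \ref{M3} the solution is
\[
\zeta'(a,w)=\Big(\lambda^{-1}\big(\zeta^x(a,\kappa w+w_b)-\pi_s(a)\big),\ y_b+\kappa\zeta^y(a,\kappa w+w_b)\Big).
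\]
If $|\alpha|<r$, then $s_\alpha\zeta^x_\alpha\in[-0.1,2]$, so $|\zeta^x_\alpha-s_\alpha|\leq1.1$. Hence this solution is admissible with a uniform margin. Differentiating~\eqref{eq:implicit} expresses the derivatives of $\zeta'$ that occur in the definition of admissibility as smooth functions of the same derivatives of $\zeta$ and of the $r$-jet of $f$. They therefore change by $O(\eta)$ when \ref{M3} is replaced with $f$, and $Z'$ is admissible.

Apply $\partial_a^\alpha$ to~\eqref{eq:implicit}, with $|\alpha|=r$. The coefficient of $\zeta'_\alpha$ is $D_hf^h-D_w\zeta\,D_hf^w$, which is $A^{-1}$. Apart from $\zeta_\alpha(\bar w)$ and $(s_\alpha,0)$, every other term is a product of quantities bounded by admissibility and of at least one derivative of $f$ that vanishes in \ref{M3}. This gives~\eqref{eq:top}.

Finally, differentiate~\eqref{eq:implicit} $r+1$ times, at least once in $w$. The highest derivative of $\zeta'$ again has coefficient $A^{-1}$, and $\|A\|\leq2$. The derivatives of order $r+1$ of $\zeta$ contribute at most $(\kappa+O(\eta))|Z|_1$. The coefficients $\zeta'_\alpha$ with $|\alpha|=r$ enter linearly, multiplied by $D_hf^w$ or by a second derivative of $f$ in the phase variables, and these are $O(\eta)$. All remaining terms are bounded in terms of $\|f\|_{r+1}$. Since $|Z'|_0\leq2|Z|_0+3$, we obtain~\eqref{eq:lip}.
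\end{proof}

We also need forward iterates of $C^0$. Consider families of graphs $\xi=c(a,y)$ over $I\times[-3/2,3/2]$ with $|c^x|\leq5$, $|c^w|\leq1$ and $|\partial_yc|\leq1/10$. This class is preserved by the graph transforms of the branches with $\lambda=2/3$. Let $\mathcal C$ be the set of images of $C^0$ under compositions of these transforms. For $j\leq r+2$, differentiating the graph transform bounds the $j$-th derivative in $(a,y)$ of the new graph by $2/3+O(\eta)$ times that of the old one, plus terms involving only $f$ and lower derivatives. By induction on $j$, the set $\mathcal C$ is bounded in $C^{r+2}$. Its closure $\overline{\mathcal C}$ in $C^{r+1}$ is therefore compact.

\begin{proof}[Proof of Proposition~\ref{prop:slow}]
We define discs $Z_0=Z^l,Z_1,Z_2,\dots$ by Lemma~\ref{lem:pullback}, choosing $\lambda$ by one rule during the first $N$ steps and by another rule afterwards. All constants below are independent of $a_0$ and $l$.

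\medskip\noindent\emph{Step 1: the first $N$ steps.}
Fix $H\geq100$, much larger than $K$, $|Z_0|_0$ and $|Z_0|_1$. Take $\lambda=3/2$ if the current disc satisfies $\max_{|\alpha|=r}|\zeta^x_\alpha(0)|\geq H$, and $\lambda=2/3$ otherwise. Then the bounds
\begin{equation}\label{eq:H}
|\zeta^x_\alpha|\leq2H,\quad|\zeta^y_\alpha|\leq H/100\quad(|\alpha|=r),\qquad|Z|_1\leq H/100
\end{equation}
are preserved. Indeed, by~\eqref{eq:top} the new $x$-coefficients are at most $\frac23(2H+1)+O(\eta H)$ in the first case and $\frac32(1.01H+1)+O(\eta H)$ in the second. The other two bounds follow directly from~\eqref{eq:top} and~\eqref{eq:lip}.

Take any point of $Z_N$ at $a=a_0$, and let $w_i$ be the $w$-coordinate of its iterate in $Z_i$. Let $\ell_N=dx+t_Ndy$ with $|t_N|\leq1$. Define $\ell_i=dx+t_idy$ and numbers $\mu_i$ by
\[
\ell_{i+1}\circ A_i(w_{i+1})=\mu_i\ell_i\qquad(0\leq i<N),
\]
where $A_i$ is the matrix of the step from $Z_i$ to $Z_{i+1}$. Then $|t_i|\leq1$, and $\mu_i=1/\lambda+O(\eta)$ for the value of $\lambda$ used at that step. We claim that
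\begin{equation}\label{eq:growth}
\mu_0\cdots\mu_{N-1}\geq\tfrac16\big(1-\tfrac1{6H}\big)^{-N}.
\end{equation}
For $|\alpha|=r$ put $v_{i,\alpha}=\ell_i(\zeta_{i,\alpha}(w_i))$, and let $v_i=\max\{H/2,\max_\alpha|v_{i,\alpha}|\}\leq3H$. By~\eqref{eq:H} and~\eqref{eq:top},
\[
|v_{i,\alpha}-\zeta^x_{i,\alpha}(0)|\leq H/50,\qquad v_{i+1,\alpha}=\mu_i\big(v_{i,\alpha}-s_\alpha+O(\eta)\big).
\]
If $|v_{i,\alpha}|\geq H/4$, then $s_\alpha$ is the sign of $v_{i,\alpha}$. So $|v_{i+1,\alpha}|\leq\mu_i(v_i-1/2)$, and this is also clear if $|v_{i,\alpha}|<H/4$. Moreover $H/2\leq\mu_i(v_i-1/2)$, because either $\mu_i\geq1.4$, or $\mu_i\geq0.6$ and $v_i\geq0.98H$. Thus $v_{i+1}\leq\mu_iv_i(1-1/(6H))$, which proves~\eqref{eq:growth}.

\medskip\noindent\emph{Step 2: matching the jets of order $r-1$.}
From $Z_N$ on, always take $\lambda=2/3$. The discs remain admissible. For $n>N$ let $z_n(a)$ be the point of $Z_n$ with $w=0$, and put $z_i(a)=f_a^{n-i}(z_n(a))\in Z_i$ for $N\leq i\leq n$. The $w$-coordinate is contracted by $\kappa$ up to $O(\eta)$, and the other coordinates are given by admissible discs. So, by downward induction, the $(r-1)$-jets of all the $z_i$ at $a_0$ are uniformly bounded.

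Let $c_n$ represent $C^0$, and let $c_i\in\mathcal C$ be its successive transforms by the same branches. Put $d_i(a)=\xi(z_i(a))-c_i(a,y(z_i(a)))$. The function $f^\xi_a-c_{i-1}(a,f^y_a)$ vanishes on the graph of $c_i$. Integrating its derivative along the segment from this graph to $z_i(a)$ with constant $y$, we find
\[
d_{i-1}(a)=M_i(a)d_i(a),\qquad\|M_i(a_0)\|\leq3/4,
\]
where the matrices $M_i$ have uniformly bounded $(r-1)$-jets at $a_0$. By the Leibniz rule, the $(r-1)$-jet of $d_N$ is $O((n-N)^r(3/4)^{n-N})$.

Let $n\to\infty$ along a subsequence. We obtain $C\in\overline{\mathcal C}$ and points $z(a)\in Z_{N,a}$ and $z'(a)\in C_a$, with the same $y$-coordinate and the same $(r-1)$-jet at $a_0$. We take the $w$-coordinate of $z(a)$ to be the limiting Taylor polynomial, of degree less than $r$. By~\eqref{eq:H}, the $r$-jets of $z$ and $z'$ are bounded independently of $N$. Hence, for $a$ close to $a_0$,
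\begin{equation}\label{eq:K1}
|z(a)-z'(a)|\leq K_1|a-a_0|^r,\qquad K_1\text{ independent of }N .
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.}
Let $\widehat C_a$ be the image under $f_a^N$ of a small piece of $C_a$ around $z'(a)$. It has slope at most $1/10$ over the $y$-axis, since all branches preserve this cone. The implicit function theorem gives $z_a\in\widehat C_a$ and $\Delta(a)$ with $z_a+\Delta(a)\partial_x\in Z^l_a$ and $\Delta(a_0)=0$.

Apply Step 1 to the point $z(a_0)$, regarding $\ell_i$ as a linear form on $TM$ that vanishes on $TZ_i$. Choose $t_N$ so that $\ell_N$ also vanishes on $TC$; the slope bounds give $|t_N|\leq1$. Then $\ell_0\circ Df^N_{a_0}=\ell_N/(\mu_0\cdots\mu_{N-1})$. The form $\ell_0$ vanishes on $TZ^l\oplus T\widehat C$, and $\ell_0(\partial_x)=1$. Linearizing the equation that defines $\Delta$, we get
\[
\Delta(a)=\ell_0\big(f^N_a(z(a))-f^N_a(z'(a))\big)+o(|a-a_0|^r)=\frac{\ell_N(z(a)-z'(a))}{\mu_0\cdots\mu_{N-1}}+o(|a-a_0|^r).
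\]
So the derivatives of $\Delta$ of order less than $r$ vanish at $a_0$. By~\eqref{eq:growth} and~\eqref{eq:K1}, those of order $r$ are as small as we wish when $N$ is large.

Fix such an $N$. There are finitely many compositions of $N$ branches, the orbit of $z(a_0)$ crosses the boxes $Q_b$ at a definite distance from their boundaries, and $\overline{\mathcal C}$ is compact. Hence $\Delta$ is defined and bounded in $C^{r+1}$ on a neighborhood of $a_0$ in $I$, with size and bound independent of $a_0$. Taylor's formula gives (3), with $\eps/2$ in place of $\eps$, for all small $\varrho$. For given $\varrho$ and $a_0$, replace $C$ with a sufficiently close element of $\mathcal C$. Then (1), (2) and (3) hold.
\end{proof}

\subsection{Persistent tangencies}
We now approximate a given $C^\infty$ family $f\in\mathscr U$ by a family as in Definition~\ref{def:Berger}. We make three arbitrarily small perturbations, keeping the name $f$ after each one.

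\medskip\noindent\emph{Linearization.}
By \ref{U1}, polynomial changes of coordinates depending smoothly on $a$ remove all nonlinear terms of degree at most $r$ at $P_a$ and at $S_a$. The remainder is smooth in $(a,z)$ and vanishes to order $r+1$ at $z=0$. Cutting it off in a ball of radius $\rho$ is a perturbation of $C^r$-size $O(\rho)$. So we may assume that $f$ is linear near $P$ and near $S$.

In the linear chart at $S$ we write $f_a=(\gamma_1x,\Omega w,\gamma_2y)$, with multipliers depending on $a$. The strong unstable leaves are the vertical lines in $\{w=0\}$. Iterating the point in \ref{U5} backward, we get a point $(x_0,0,y_0)$ of this chart and a local equation $\Theta(a,x,w,y)=0$ of $W^s(P_a)$ such that
\begin{equation}\label{eq:fold}
\Theta=\Theta_y=0,\qquad\Theta_x\neq0,\qquad\Theta_{yy}\neq0\qquad\text{at }(x_0,0,y_0).
\end{equation}
By the implicit function theorem this point has a smooth local continuation $(x_0(a),0,y_0(a))$, still satisfying \ref{U5}. By compactness, such a continuation exists over every sufficiently small box of parameters. The next perturbation does not affect these data.

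\medskip\noindent\emph{Persistent heteroclinic orbits.}
Take $\varrho$ small, dividing the half side of $I$. The boxes
\[
J(a_0)=\{a\in I:|a-a_0|\leq\varrho\},\qquad a_0\in\varrho\mathbb Z^k\cap I,
\]
cover $I$. Distribute the $D=4^kr$ indices $l$ among the classes of $\varrho\mathbb Z^k$ modulo $4\varrho\mathbb Z^k$, with $r$ indices for each class. Let $\phi$ be a bump function equal to $1$ on $\{|a|\leq3/2\}$ and supported in $\{|a|<2\}$. With the functions given by Proposition~\ref{prop:slow}, put
\[
\tau_l(a)=\sum_{a_0}\phi\Big(\frac{a-a_0}\varrho\Big)\Delta_{l,a_0}(a),
\]
the sum being over the $a_0$ in the class of $l$. The summands have disjoint supports, so $\|\tau_l\|_r=O(\eps)$ uniformly in $\varrho$. Let $\beta_l$ be a fixed bump function supported in $E_l$ and equal to $1$ near $Z^l$. Precompose $f_a$ with $z\mapsto z+\sum_l\beta_l(z)\tau_l(a)\partial_x$.

This perturbation has size $O(\eps)$. After it, each point $z_a$ of Proposition~\ref{prop:slow} belongs to $W^u(P_a)\cap W^s(S_a)$ for $|a-a_0|\leq3\varrho/2$. Its orbit meets $E_l$ and no other $E_{l'}$. We thus have $r$ heteroclinic orbits over a neighborhood of each $J(a_0)$, and at any given parameter all these orbits are different.

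\medskip\noindent\emph{From heteroclinic orbits to tangencies.}
Consider one of these orbits and choose a point of it in the linear chart at $S$. The tangent line of $W^u(P_a)$ stays in a narrow cone around the $y$-axis of the model in the boxes $Q_b$, $E_l$ and $B_S$. Therefore it has a non-zero $y$-component in the linear chart. Near the chosen point, $W^u(P_a)$ thus contains a graph $(c^x(a,y),c^w(a,y),y)$ with $c^x(a,0)=0$.

Take a small ball around this point that avoids the closures of all the other orbits considered and the rest of its own orbit. Postcompose $f_a$ with the translation by $\gamma_1^{-n}u\,\partial_x$, cut off to this ball and to a neighborhood of $J(a_0)$. After $n$ further iterates, the graph contains the curve
\[
Y\longmapsto\big(u+\gamma_1^nc^x(a,\gamma_2^{-n}Y),\ \Omega^nc^w(a,\gamma_2^{-n}Y),\ Y\big).
\]
As $\gamma_1<\gamma_2$, it converges to $(u,0,Y)$ with all derivatives in $(a,u,Y)$. Indeed, differentiation in $a$ only introduces factors polynomial in $n$. By~\eqref{eq:fold} and the implicit function theorem, there are $u_n(a)\to x_0(a)$ and $Y_n(a)\to y_0(a)$ in $C^\infty$ such that, for $u=u_n(a)$, this curve has contact of multiplicity two with $\{\Theta=0\}$ at $Y=Y_n(a)$. The perturbation $\gamma_1^{-n}u_n(a)$ tends to zero in $C^\infty$.

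We do this for all the heteroclinic orbits at once. For large $n$, each new homoclinic orbit follows its heteroclinic orbit and then the orbit of $(x_0,0,y_0)$. So it avoids the supports of the other perturbations and meets exactly one $E_l$. The tangencies are therefore independent.

It remains to check the two conditions in \ref{U4}. The tangent line at the new tangency tends to the vertical line at $(x_0,0,y_0)$, so the first one follows from \ref{U5}. Pulling $d\Theta$ back by $n$ iterates gives $(\gamma_1^n\Theta_x,\Theta_w\Omega^n,\gamma_2^n\Theta_y)$. Its $w$-part is negligible compared with its $x$-part, and it vanishes on the tangent line of $W^u(P_a)$. So its kernel tends to $TW^u(P_a)\oplus TW^s(S_a)$ at the heteroclinic point, uniformly in $a$. In $E_l$ the plane $TW^s(S_a)$ has slope at most $1/10$ over the $w$-space, and the inverse branches preserve this bound. Going back to $C^0_a$, we obtain the second condition for large $n$. The tangencies are simple, and Theorem~\ref{thmB} is proved. \qed

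\section{Proof of Theorems~\ref{thmA} and~\ref{thmC}: entropy from persistent tangencies}\label{sec:final}

Let $P$ be dominant on $U$. For $0<\eps<1/2$ put
\[
U_\eps=\{g\in U:\htop(g)>(1-\eps)\chi(g)/r\}.
\]
\emph{This set is open.} Indeed, by the variational principle, Definition~\ref{def:dominant}(ii) and Theorem~\ref{thm:Katok}, each $g\in U_\eps$ has a horseshoe with entropy greater than $(1-\eps)\chi(g)/r$. The horseshoe persists and $\chi$ is continuous. By Definition~\ref{def:dominant}(i), a diffeomorphism lying in every $U_\eps$ has entropy $\chi/r$ and no measure of maximal entropy.

\begin{prop}\label{prop:main}
Let $\mathscr U$ be a dominant Berger domain. Every $f\in\mathscr D$ can be $C^r$-approximated by families with values in $U_\eps$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thmC}]
As $U_\eps$ is open and $\I^k$ is compact, the families in $\mathscr U$ with values in $U_\eps$ form an open set. It is dense by Proposition~\ref{prop:main}. Let $\mathscr R$ be the intersection of these sets for $\eps=1/j$, $j\geq3$.
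\end{proof}

The proposition follows from two lemmas. In both, $f$ is a $C^\infty$ family with values in $U$, and a \emph{small perturbation} is a $C^\infty$ family that is arbitrarily $C^r$-close to $f$ and equal to $f$ near $P$. It is also required to preserve any given finite set of persistent tangencies independent of those in the statement.

\begin{lem}\label{lem:order}
Let $f$ be linear near $P$, with two independent persistent tangencies over $J$: a leading one of multiplicity $j\geq2$ and a simple one. Then a small perturbation of $f$ has a leading persistent tangency of multiplicity $j+1$ over $J$, independent of the preserved ones.
\end{lem}

\begin{lem}\label{lem:horseshoe}
Let $k\geq0$. Assume that $m=2$ or that $f$ is linear near $P$. If $f$ has a leading persistent tangency of multiplicity $r+1$ over $J$, then a small perturbation of $f$ takes values in $U_\eps$ for all $a\in J$.
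\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Treat the boxes of Definition~\ref{def:Berger} one at a time. Over a box $J$, applying Lemma~\ref{lem:order} $r-1$ times turns its $r$ simple tangencies into a leading tangency of multiplicity $r+1$. Then apply Lemma~\ref{lem:horseshoe}. The tangencies over the boxes not yet treated are preserved. Since $U_\eps$ is open, the conclusion over the boxes already treated survives if the later perturbations are small enough.
\end{proof}

On surfaces we use the following combination of the theorems of Newhouse and of Gonchenko, Turaev and Shilnikov.

\begin{thm}[{\cite{N79,GTS07}; see also~\cite[\S1.1]{MT}}]\label{thm:GTS}
Let $g$ be a $C^\infty$ surface diffeomorphism with a homoclinic tangency of a dissipative saddle $P$. Every $C^r$-neighborhood of $g$ contains a non-empty open set in which the $C^\infty$ diffeomorphisms having a homoclinic tangency of multiplicity $r+1$ of the continuation of $P$ are dense.
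\end{thm}

\begin{proof}[Proof of Theorem~\ref{thmA}]
It suffices to find a non-empty open set with a dominant saddle in which every $U_\eps$ is dense. If $m\geq3$, take $\{f_0:f\in\mathscr U\}$, with $\mathscr U$ given by Theorem~\ref{thmB}. This set is open, because $(g\circ f_0^{-1}\circ f_a)_a\in\mathscr U$ for $g$ near $f_0$. Density follows from Proposition~\ref{prop:main}.

If $m=2$, let $F$ be equal to $\varphi^1$ on the unit box of a chart, and to $(x,2+v)\mapsto(1/2+v,v^2-x)$ near $(0,2)$. The diffeomorphism $F\circ G$ of Proposition~\ref{prop:dominant} has a homoclinic tangency at $(1/2,0)$. Apply Theorem~\ref{thm:GTS}, and then Lemma~\ref{lem:horseshoe} with $k=0$. On a surface every tangency is leading.
\end{proof}

\subsection{Shears}
Both lemmas use the same perturbations. Take the linear charts at $P_a$ or, if $m=2$, smooth charts in which the local invariant manifolds are the axes. After rescaling, we work in the unit box $B$, which represents an arbitrarily small neighborhood of $P_a$. Replace a leading persistent tangency over $J$ by a forward iterate $p_a\in\{y=0\}$ in the interior of $B$. Near $p_a$ the unstable manifold contains an arc
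\begin{equation}\label{eq:arc}
t\longmapsto\big(\xi(a,t),y(a,t)\big),\qquad t=x-x(p_a).
\end{equation}
A homoclinic orbit accumulates only at $P_a$. So, by independence and compactness, there are closed balls $D_a$ of fixed radius around $p_a$ that meet the closures of the orbits of all the tangencies considered only at $p_a$, for $a$ near $J$. We take them so small that the forward iterates of $D_a$ avoid $D_a$ for as long as they stay in $B$.

Fix a bump function $\beta(a,z)$ supported in the union of the sets $\{a\}\times D_a$ and equal to $1$ near $\{(a,p_a):a\in J\}$. The \emph{shear} at $p$ with profile $\pi(a,t)$ consists in postcomposing $f_a$ with
\[
z\longmapsto z+\beta(a,z)\,\pi\big(a,x-x(p_a)\big)\,\partial_y .
\]
It is a small perturbation if $\pi$ is smooth and $C^r$-small. Near $p_a$ it replaces $y(a,t)$ with $y(a,t)+\pi(a,t)$ in~\eqref{eq:arc}, while $\{y=0\}$ remains in the stable manifold.

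\subsection{Parametrized rescaling: proof of Lemma~\ref{lem:order}}
Write $f_a(\xi,y)=(\Lambda\xi,\gamma y)$ on $B$ and $\lambda=\lambda_1$. We often omit the dependence on $a$. Let~\eqref{eq:arc} be the arc at the first tangency $p$, so that $y(a,t)=c(a)t^j+O(t^{j+1})$ with $c\neq0$. Let $p'\in\{y=0\}$ and $q'=(0,y')$ be points of the simple tangency orbit in the interior of $B$, with $f^\tau(q')=p'$. The plan is to produce near $p$ a piece of $W^s(P)$ whose $j$-th Taylor coefficient is $c(a)$ and whose lower coefficients are small.

Let $\Theta(a,\xi,v)$ be the $y$-coordinate of $f_a^\tau(\xi,y'+v)$. By the Morse lemma with parameters in the single variable $v$, for a suitable sign,
\[
\pm\Theta=\Theta_0(a,\xi)+V^2,\qquad v=\Psi_0(a,\xi)+V\Psi_1(a,\xi,V),
\]
where $\Theta_0(a,0)=\Psi_0(a,0)=0$ and $\Psi_1(a,0,0)\neq0$. Simplicity gives $b(a)=\partial_x\Theta_0(a,0)\neq0$. Since $\lambda$ is the simple leading eigenvalue of $\Lambda$,
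\[
k_n(a,t)=\lambda^{-n}\big(\Theta_0(a,\Lambda^n\xi(a,t))-\Theta_0(a,\Lambda^n\xi(a,0))\big)\longrightarrow b(a)t
\]
in $C^\infty$. Here and below, derivatives in $a$ only add factors polynomial in $n$ to exponentially small terms. Put
\[
s_n=(\gamma^{-n}\lambda^{n/2})^{1/(j-1/2)},\qquad s=s_nu,
\]
where $u$ ranges over a compact interval of $(0,\infty)$. A shear at $p'$, with profile independent of $t$, turns the equation of the stable manifold near $q'$ into
\[
\Theta_0(a,\xi)+V^2=\Theta_0(a,\Lambda^n\xi(a,0))+\lambda^ns .
\]
Pull this hypersurface back by $n$ iterates in $B$. For $t$ near $0$ and for either sign, it contains the curve $(\xi(a,t),Y(t))$, where
\[
Y(t)=\gamma^{-n}\big(y'+\Psi_0(a,\Lambda^n\xi(a,t))+V\Psi_1(a,\Lambda^n\xi(a,t),V)\big),\quad V=\pm\lambda^{n/2}\sqrt{s-k_n(a,t)} .
\]
It is transverse to $\partial_y$ along this curve, because $V\neq0$. The intermediate iterates stay close to the forward orbit of $p$ or to the backward orbit of $q'$. So they avoid the supports of the shears at $p$ and $p'$.

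In the rescaled variable $T=t/s$ we have
\[
Y(t)=Y^0(t)\pm s_n^{\,j}u^{1/2}W_n(a,u,T),\qquad Y^0(t)=\gamma^{-n}\big(y'+\Psi_0(a,\Lambda^n\xi(a,t))\big).
\]
Here $Y^0\to0$ in $C^\infty$ as a function of $(a,t)$. Since $k_n(a,sT)/s=T\int_0^1\partial_tk_n(a,\theta sT)\,d\theta$, we also have
\[
W_n(a,u,T)\longrightarrow\Psi_1(a,0,0)\sqrt{1-b(a)T}
\]
in $C^\infty$, for $T$ near $0$. All the Taylor coefficients $w_i(a)$ of the limit at $T=0$ are non-zero. Hence the Taylor coefficients of $Y$ at $t=0$ are
\begin{equation}\label{eq:Yi}
Y_i=o(1)\pm s_n^{\,j-i}u^{1/2-i}\big(w_i(a)+o(1)\big),
\end{equation}
where the terms $o(1)$ tend to zero in $C^\infty$ as functions of $(a,u)$.

Choose the sign so that $\pm w_j/c>0$, which is possible since $J$ is connected. The equation $\pm u^{1/2-j}w_j(a)=c(a)$ then has a unique positive solution, and this solution is non-degenerate. By the implicit function theorem, the equation $Y_j=c(a)$ has a solution $u=u_n(a)$ on a neighborhood of $J$, converging in $C^\infty$. With this choice the profile of the shear at $p'$ tends to zero in $C^\infty$. By~\eqref{eq:Yi}, so do $Y_0,\dots,Y_{j-1}$, while $|Y_{j+1}|\to\infty$ uniformly.

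Apply the shear at $p$ with profile $\pi(a,t)=\sum_{i<j}Y_it^i$. For large $n$, the difference $y(a,t)+\pi(a,t)-Y(t)$ vanishes to order exactly $j+1$ at $t=0$. This is a persistent tangency of multiplicity $j+1$ over $J$. Its orbit meets $D_a$, so it is independent of the preserved ones.

Finally, its tangent vector near $q'$ is $(\Lambda^n\partial_t\xi,\gamma^nY_1)$. The first component is $O(\lambda^n)$, and
\[
\gamma^nY_1=O(\lambda^n)\pm\lambda^{n/2}s^{-1/2}(w_1+o(1)).
\]
So the point and its tangent line converge to $q'$ and the $y$-axis. After $\tau$ iterates they are close to those of the tangency at $p'$. In particular the tangent line has a non-zero $x$-component there, and the new tangency is leading. \qed

\subsection{Proof of Lemma~\ref{lem:horseshoe}}
This is the oscillation argument of~\cite{N78,DN}, carried out uniformly in the parameter. Take $B$ so small that the map $(\xi,y)\mapsto(\bar\xi,\bar y)$ satisfies on $B$
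\begin{equation}\label{eq:rates}
|\bar\xi|\leq\gamma^{-3/2}|\xi|,\qquad\bar y/y\geq\gamma^{1-\eps/2}\quad(y\neq0).
\end{equation}
In~\eqref{eq:arc}, $y(a,t)$ is $t^{r+1}$ times a smooth function. If $\phi$ is a bump function equal to $1$ on $[-1,1]$, the profile $-\phi(t/\rho)y(a,t)$ has $C^r$ norm $O(\rho)$. Fix a small $\rho$. After this shear, the arc $\{|t|\leq\rho\}$ lies in $\{y=0\}$. It is the image under $f_a^\tau$ of a segment $\{(0,Y(a,t)):|t|\leq\rho\}\subset B$, for some fixed $\tau$.

Now add to the profile the term $\eps_N\sin(Nt)$, where $\eps_N=N^{-r}/\log N$. Its $C^r$ norm tends to zero as $N\to\infty$. Let $g$ be the resulting diffeomorphism at a parameter $a\in J$, and put
\[
R=\{(\xi,Y(a,t)):|\xi|\leq\eps_N^{3/2},\ |t|\leq\rho\}.
\]
As $N\eps_N\leq1$, the $y$-coordinate of $g^\tau$ on $R$ is $\eps_N\sin(Nt)+O(\eps_N^{3/2})$, uniformly in $a\in J$. The conditions $|Nt-2\pi i|\leq\pi/2$ define at least $\rho N/4$ pairwise disjoint compact boxes $R_i\subset R$, for large $N$.

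Say that a path in one of these boxes \emph{crosses} it if it joins the two faces where $t$ is extremal. A path crossing $R$ has a subpath crossing each $R_i$. The image of this subpath under $g^\tau$ lies in $D_a$ and joins $\{y\leq-\eps_N/2\}$ to $\{y\geq\eps_N/2\}$. Let $n$ be the least integer with $\gamma^{(1-\eps/2)n}\eps_N\geq2$. By~\eqref{eq:rates}, a further subpath stays in $B$ for $n$ more iterates, and then joins $\{y=-1\}$ to $\{y=1\}$ inside $\{|\xi|\leq\eps_N^{3/2}\}$. This last path contains a path crossing $R$.

Consequently every finite sequence of boxes $R_i$ is visited by an orbit of $g^{n+\tau}$, and
\[
\htop(g)\geq\frac{\log(\rho N/4)}{n+\tau}\ \xrightarrow[N\to\infty]{}\ \Big(1-\frac\eps2\Big)\frac{\log\gamma}r
\]
uniformly in $a\in J$. So $g\in U_\eps$ for all $a\in J$ when $N$ is large. \qed

\end{document}
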